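\documentclass[leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\Bnorm}[1]{\Big\|#1\Big\|}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{\bfseries Multiplier estimates and invariant subspaces for contractions on noncommutative $L^p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

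\begin{abstract}
Suppose that $p$ or its conjugate exponent is an even integer. We prove that every contraction on a noncommutative $L^p$-space satisfies Matsaev's inequality up to a constant, once the multiplier norm is replaced by the Mikhlin norm. Likewise, every $C_0$-semigroup of contractions on such a space has a H\"ormander functional calculus, and hence a bounded $H^\infty$ calculus. We assume no positivity, no complete boundedness and no dilation. The proof applies to any Banach space on which some power of the norm is a polynomial. Finally, for all $1<p<\infty$, we extend the theorem of Brown, Chevreau and Pearcy on contractions with rich spectrum to three classes of operators on noncommutative $L^p$-spaces, one of which consists of all positive contractions.
\end{abstract}

\section{Introduction}

Von Neumann's inequality gives every Hilbert space contraction a functional calculus. In 1971, Matsaev proposed an $L^p$ version of it, which appeared in Nikolski's list of problems on invariant subspaces \cite{Nik}. He asked whether
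\begin{equation}\label{Matsaev}
\norm{P(T)}_{L^p(\Omega)\to L^p(\Omega)}\leq \norm{P(S)}_{\ell^p\to\ell^p}
\end{equation}
for all contractions $T$ on $L^p(\Omega)$ and all complex polynomials $P$, where $S$ is the shift. Peller \cite{Pel} raised the corresponding problem for the Schatten space $S^p$. Arhancet \cite{Arh} extended it to the noncommutative $L^p$-space of a von Neumann algebra $M$, where it takes the form
\begin{equation}\label{Peller}
\norm{P(T)}_{L^p(M)\to L^p(M)}\leq \norm{P(S)\otimes \mathrm{Id}_{S^p}}_{\ell^p(S^p)\to\ell^p(S^p)}.
\end{equation}
He proved (\ref{Peller}) for several classes of Schur and Fourier multipliers by constructing dilations; see also \cite{ArK}. This route is not available in general. Drury \cite{Dru} disproved (\ref{Matsaev}) for $p=4$, and even a completely positive contraction on a noncommutative $L^p$-space may have no isometric dilation \cite{JLM}.

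The interest of (\ref{Matsaev}) and (\ref{Peller}) is that they transfer the multiplier theorems of harmonic analysis to $T$. For instance, put
$$
\norm{P}_{\rm Mik}=\sup_{|z|=1}\big(|P(z)|+|(1-z)P'(z)|\big).
$$
By the vector-valued Marcinkiewicz theorem \cite{Bou}, the right-hand side of (\ref{Peller}) is at most $C_p\norm{P}_{\rm Mik}$. So one may ask whether the consequence survives without the inequality.

\begin{quest}\label{question}
Let $1<p<\infty$. Does $\norm{P(T)}\leq C_p\norm{P}_{\rm Mik}$ hold for every contraction $T$ on $L^p(M)$? Does the negative generator of every $C_0$-semigroup of contractions on $L^p(M)$ have a bounded $H^\infty$ calculus?
\end{quest}

For operators on $L^p(\Omega)$ with a positive contractive majorant, the answer is affirmative by dilation and transference; see \cite{CoW} and \cite[Chapter 10]{HNVW}. The same method treats those noncommutative semigroups which admit a dilation \cite{JMX}, \cite{Arh}. For an arbitrary contraction, Haase's transference principle \cite{Haa2} loses a factor $\log(\deg P)$. We know of no answer to Question \ref{question} in the literature for any $p\neq2$.

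Our main result answers it for infinitely many exponents, including Drury's. We write $p^*$ for the conjugate exponent of $p$.

\begin{thm}\label{main}
Suppose that $p$ or $p^*$ is an even integer, and let $M$ be any von Neumann algebra. Every contraction $T$ on $L^p(M)$ satisfies
\begin{equation}\label{discrete}
\norm{P(T)}\leq C_p\norm{P}_{\rm Mik}
\end{equation}
for all complex polynomials $P$.
\end{thm}

We deduce this from a theorem on semigroups, which holds on a much larger class of spaces. We say that a Banach space $X$ has a \emph{polynomial norm of degree $p$} if $\norm{x}^p=L(x,\ldots,x)$ for some bounded real-valued $\R$-multilinear form $L$ on $X^p$. For even $p$, the formula $\norm{x}_p^p=\mathrm{tr}\big((x^*x)^{p/2}\big)$ shows that $L^p(M)$ and all its closed subspaces are examples. We denote by $\norm{\cdot}_{\mathcal H^\gamma}$ the H\"ormander norm of order $\gamma$, which is recalled in \S2.

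\begin{thm}\label{semigroup}
Let $\gamma>\frac12$. Let $X$ be a complex Banach space with a polynomial norm of degree $p$, or let $X=L^p(M)$ with $p^*$ an even integer. For every $C_0$-semigroup of contractions $(T_s)_{s\geq0}$ on $X$ and every $b\in L^1(\R_+)$,
\begin{equation}\label{continuous}
\Bnorm{\int_0^\infty b(s)T_s\,ds}\leq C_{p,\gamma}\norm{\widehat b}_{\mathcal H^\gamma}.
\end{equation}
In particular, the negative generator has a bounded $H^\infty(\Sigma_\theta)$ calculus for every $\theta\in(\frac\pi2,\pi)$, where $\Sigma_\theta=\{z\neq0:|\arg z|<\theta\}$.
\end{thm}

The proof differentiates a convex function along a subordinated semigroup. This idea goes back to Stein \cite{Ste}, and Carbonaro and Dragi\v cevi\'c \cite{CaD} used a Bellman function in a similar way to obtain a functional calculus for symmetric contraction semigroups. Here the only function at our disposal is $\norm{\cdot}^p$. To estimate $y=\int b(s)T_sx\,ds$, we follow the flow from all the points $y+\lambda x$ with $\lambda$ large, and then extrapolate a polynomial in $\lambda$ back to $\lambda=0$.

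The other classical use of von Neumann's inequality is the construction of invariant subspaces. A subset $\Lambda$ of the unit disc $\D$ is \emph{dominating} if $\sup_\Lambda|f|=\norm{f}_\infty$ for all $f\in H^\infty(\D)$. Brown, Chevreau and Pearcy \cite{BCP1} proved that a Hilbert space contraction $T$ has a nontrivial closed invariant subspace if $\sigma(T)\cap\D$ is dominating. Some hypothesis is needed, in view of the recent counterexamples on Hilbert space and on $L^p$; see \cite{KmL}, \cite{MaG} and the references there. The Banach space theorem of Ambrozie and M\"uller \cite{AmM} requires $\norm{P(T)}\leq C\norm{P}_\infty$. As is stressed in \cite{GMM}, this excludes most contractions on $\ell^p$, beginning with the shift. Our second result needs no bound of this kind, and it holds for all exponents.

\begin{thm}\label{invariant}
Let $1<p<\infty$ and let $M$ be a von Neumann algebra with a semifinite normal faithful trace. Let $T$ be a contraction on $L^p(M)$ with one of the following properties.
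\begin{enumerate}
\item $T$ is positive.
\item $T$ maps $L^1(M)\cap M$ into itself, contractively for both $\norm{\cdot}_1$ and $\norm{\cdot}_\infty$.
\item $T^k=QU^kJ$ for all $k\geq0$, where $U$ is a surjective isometry of a noncommutative space $L^p(N)$ and $J$, $Q$ are contractions.
\end{enumerate}
If $\sigma(T)\cap\D$ is dominating, then $T$ has a nontrivial closed invariant subspace.
\end{thm}

In \S2 we collect notation and three inequalities for polynomial norms. Theorem \ref{semigroup} is proved in \S3, Theorem \ref{main} in \S4 and Theorem \ref{invariant} in \S5. In \S6 we state what remains unproved.

\section{Preliminaries}

We refer to \cite{PiX} for noncommutative $L^p$-spaces. For $1<p<\infty$ they are uniformly convex of power type, and the dual of $L^p(M)$ is $L^{p^*}(M)$. For $1<p\leq2$ we have, by \cite{BCL} and \cite{RiX},
\begin{equation}\label{convexity}
\Bnorm{\frac{x+y}2}_p^2+(p-1)\Bnorm{\frac{x-y}2}_p^2\leq\frac{\norm{x}_p^2+\norm{y}_p^2}2.
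\end{equation}

Put $\widehat b(\xi)=\int b(s)e^{-is\xi}ds$. Fix an even function $\eta\geq0$ in $C_c^\infty(\R\setminus\{0\})$ such that $\sum_{l\in\mathbb Z}\eta(2^{-l}\xi)=1$ for $\xi\neq0$, and set
$$
\norm{m}_{\mathcal H^\gamma}=\sup_{t>0}\norm{\eta\, m(t\,\cdot)}_{W^{\gamma,2}(\R)}.
$$
This norm is invariant under dilations. For $\gamma=1$ it is dominated by $\sup_\xi(|m(\xi)|+|\xi m'(\xi)|)$. For $\gamma>\frac12$, the Sobolev space $W^{\gamma,2}(\R)$ is an algebra of bounded functions. Hence there is $c_\gamma\geq1$ such that
\begin{equation}\label{algebra}
\norm{m}_\infty\leq c_\gamma\norm{m}_{\mathcal H^\gamma},\qquad
\norm{m_1m_2}_{\mathcal H^\gamma}\leq c_\gamma\norm{m_1}_{\mathcal H^\gamma}\norm{m_2}_{\mathcal H^\gamma}.
\end{equation}
The letter $C$ denotes constants which depend only on $p$ and $\gamma$.

Let $X$ have a polynomial norm of degree $p$. The function $\Phi(x)=\norm{x}^p$ is smooth and convex on the underlying real space. We write $\Phi'(u)h$ for its derivative at $u$ in the direction $h$, and put
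$$
D(u,h)=\Phi(u+h)-\Phi(u)-\Phi'(u)h.
$$
The function $D(u,\cdot)$ is nonnegative and convex, and it vanishes at $0$.

\begin{lemma}\label{polynomial}
Let $u,h,k,x\in X$, $\lambda\in\R$ and $K>0$.
\begin{enumerate}
\item $D(u,\lambda h)\leq C(\lambda^2+|\lambda|^p)D(u,h)$ and $\Phi''(u)(h,h)\leq CD(u,h)$.
\item Each of $D(u,h+k)$, $D(u+k,h)$ and $|\Phi'(u+k)h-\Phi'(u)h|$ is at most $C\big(D(u,h)+D(u,k)\big)$.
\item $\displaystyle D(u,h)\leq\frac CK\int_K^{2K}D(u+sx,h)\,ds$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the equivalence of all norms on the space of real polynomials of degree at most $p$ in one or two variables.

The polynomial $q(\lambda)=D(u,\lambda h)$ satisfies $q(0)=q'(0)=0$. By convexity, $0\leq q\leq q(1)$ on $[0,1]$. So its coefficients are bounded by $Cq(1)$, which gives 1.

Next let $q(\lambda,\mu)=D(u,\lambda k+\mu h)$. By convexity, $0\leq q\leq D(u,h)+D(u,k)$ on $[0,\frac12]^2$. The three quantities in 2 are $q(1,1)$, $q(1,1)-q(1,0)-\partial_\mu q(1,0)$ and $|\partial_\mu q(1,0)|$. This gives 2.

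Finally, $q(r)=D(u+Krx,h)$ is a nonnegative polynomial of degree at most $p$. Hence $q(0)\leq C\int_1^2q(r)\,dr$, which is 3.
\end{proof}

It will be essential that the constant in 3 does not depend on $K$.

\section{The case of semigroups}

In this section $X$ has a polynomial norm of degree $p$, and $(T_s)_{s\geq0}$ is a $C_0$-semigroup of contractions on $X$ with generator $-A$. We write $T(b)=\int_0^\infty b(s)T_s\,ds$. To prove (\ref{continuous}), we may replace $T_s$ by $e^{-\varepsilon s}T_s$ and let $\varepsilon\to0$ at the end. So we assume that $\norm{T_s}\leq e^{-\varepsilon s}$ for some $\varepsilon>0$. No constant will depend on $\varepsilon$.

Fix $\alpha=\alpha(\gamma)$ with $0<\alpha<\min(1,\gamma-\frac12)$. Put $B=A^\alpha$ and $P_t=e^{-tB}$. We use the following standard facts; see \cite[Chapter 3]{Haa1} and \cite[IX.11]{Yos}.

First, $P_t=\int T_s\,d\mu_t(s)$, where $\mu_t$ is the probability measure on $(0,\infty)$ with Laplace transform $e^{-tz^\alpha}$. Thus $(P_t)$ is a semigroup of contractions which decays exponentially. It is bounded analytic, and $P_tX\subset\Dom(A)$ for $t>0$. Next,
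\begin{equation}\label{Balakrishnan}
Bu=\frac{\alpha}{\Gamma(1-\alpha)}\int_0^\infty(u-T_ru)\,\frac{dr}{r^{1+\alpha}},\qquad u\in\Dom(A).
\end{equation}
Finally, let $H_0^\infty(\Sigma_\theta)$ be the space of holomorphic functions on $\Sigma_\theta$ which are $O(\min(|z|^\delta,|z|^{-\delta}))$ for some $\delta>0$. If $\theta>\frac\pi2$, each $f$ in this space is the Laplace transform of some $b\in L^1(\R_+)$, and $f(A)=T(b)$.

The role of a square function will be played by
$$
G(w,v)=\sum_{j=1}^2\int_0^\infty D\big(P_tw,(tB)^jP_tv\big)\,\frac{dt}t,\qquad w,v\in X.
$$
We begin with a lower estimate.

\begin{prop}\label{lower}
For all $w\in X$ we have $\Phi(w)\leq C\,G(w,w)$.
\end{prop}

\begin{proof}
Let $\varphi(t)=\Phi(P_tw)$. Fix $t>0$ and put $u=P_tw$, $h=tBu$ and $k=t^2B^2u$. Then
$$
-t\varphi'(t)=\Phi'(u)h,\qquad t^2\varphi''(t)=\Phi'(u)k+\Phi''(u)(h,h).
$$
Since $(P_t)$ is contractive, $\Phi'(v)Bv\geq0$ for all $v\in\Dom(B)$. For $v=u-2h$ this reads $\Phi'(u-2h)(h-2k)\geq0$. Parts 1 and 2 of Lemma \ref{polynomial} then give
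$$
\Phi'(u)(h-2k)\geq-C\big(D(u,h)+D(u,k)\big).
$$
Using part 1 for the term $\Phi''(u)(h,h)$, we obtain
$$
t\varphi''(t)+\tfrac12\varphi'(t)\leq\frac Ct\big(D(u,h)+D(u,k)\big).
$$
We integrate this over $(0,\infty)$. The vector $tBP_tw$ tends to $0$ at both ends, and hence so does $t\varphi'(t)$. Also $\varphi(\infty)=0$. So the improper integral of the left-hand side is $\Phi(w)-\frac12\Phi(w)$.
\end{proof}

The upper estimate rests on the next lemma. It says that a vector whose norm decreases slowly along $(P_t)$ is almost fixed by $(T_s)$, in the sense of $D$.

\begin{lemma}\label{displacement}
Let $t>0$ and let $\nu$ be a real measure on $(0,\infty)$ such that
\begin{equation}\label{tail}
|\nu|\big((\sigma,\infty)\big)\leq\min(1,t\sigma^{-\alpha}),\qquad\sigma>0.
\end{equation}
Then, for all $u\in\Dom(A)$,
$$
D\Big(u,\int(T_su-u)\,d\nu(s)\Big)\leq Ct\,\Phi'(u)Bu.
$$
\end{lemma}

\begin{proof}
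Put $E_s=\Phi'(u)(u-T_su)$. Since $\Phi(T_su)\leq\Phi(u)$, we have
\begin{equation}\label{DE}
0\leq D(u,T_su-u)\leq E_s.
\end{equation}
For $h\in X$ and $r>0$, convexity and contractivity give
$$
\Phi(u)-E_r+\Phi'(u)T_rh\leq\Phi\big(T_r(u+h)\big)\leq\Phi(u+h)=\Phi(u)+\Phi'(u)h+D(u,h).
$$
Take $r<s$ and $h=u-T_{s-r}u$. Then $\Phi'(u)T_rh=E_s-E_r$ and $\Phi'(u)h=E_{s-r}$. Moreover $D(u,h)\leq CE_{s-r}$, by (\ref{DE}) and part 1 of Lemma \ref{polynomial} with $\lambda=-1$. Hence $E_s\leq C(E_r+E_{s-r})$. Averaging over $r$, we get
$$
E_s\leq\frac Cs\int_0^sE_r\,dr.
$$
The measure $|\nu|$ has mass at most $1$, and $D(u,0)=0$. By Jensen's inequality and the same two estimates,
$$
D\Big(u,\int(T_su-u)\,d\nu(s)\Big)\leq C\int E_s\,d|\nu|(s)
\leq C\int_0^\infty E_r\,\frac{|\nu|((r,\infty))}r\,dr\leq Ct\int_0^\infty E_r\,\frac{dr}{r^{1+\alpha}}.
$$
We conclude by (\ref{Balakrishnan}).
\end{proof}

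\begin{prop}\label{upper}
Let $b\in L^1(\R_+)$ be real-valued, with $\norm{\widehat b}_{\mathcal H^\gamma}\leq\delta\leq1$. For all $w\in X$,
$$
G\big(w,T(b)w\big)\leq C\delta^2\,\Phi(w).
$$
\end{prop}

\begin{proof}
By part 1 of Lemma \ref{polynomial}, we may assume that $\delta=1$. Fix $t>0$ and $j\in\{1,2\}$, and put $u=P_{t/2}w$. The function $(tz^\alpha)^je^{-tz^\alpha/2}$ belongs to $H_0^\infty(\Sigma_\theta)$ for some $\theta>\frac\pi2$, and it is real on $\R_+$. Convolving its inverse Laplace transform with $b$, we obtain a real function $\kappa\in L^1(\R_+)$ with integral $0$ such that
\begin{equation}\label{two vectors}
(tB)^jP_tT(b)w=\int(T_su-u)\kappa(s)\,ds,\qquad P_tw-u=\int(T_su-u)\,d\mu_{t/2}(s).
\end{equation}

The measure $\mu_{t/2}$ satisfies (\ref{tail}), because
$$
(1-e^{-1})\,\mu_{t/2}\big((\sigma,\infty)\big)\leq\int(1-e^{-s/\sigma})\,d\mu_{t/2}(s)=1-e^{-t\sigma^{-\alpha}/2}\leq\tfrac12t\sigma^{-\alpha}.
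$$
We claim that $C^{-1}\kappa(s)\,ds$ satisfies (\ref{tail}) as well. By dilation invariance of $\norm{\cdot}_{\mathcal H^\gamma}$, it is enough to check this for $t=1$. Then $\widehat\kappa(\xi)=(i\xi)^{j\alpha}e^{-(i\xi)^\alpha/2}\,\widehat b(\xi)$. Define $\kappa_l$ by $\widehat{\kappa_l}=\eta(2^{-l}\cdot)\,\widehat\kappa$. We have
$$
\norm{\widehat{\kappa_l}(2^l\cdot)}_{W^{\gamma,2}}\leq Ca_l,\qquad a_l=\min(2^{l\alpha},2^{-l}).
$$
By Plancherel's theorem and the Cauchy--Schwarz inequality,
$$
\int_{|s|\geq\sigma}|\kappa_l(s)|\,ds\leq Ca_l(1+2^l\sigma)^{\frac12-\gamma},\qquad\sigma\geq0.
$$
In particular $\kappa=\sum_l\kappa_l$ in $L^1(\R)$, and $\norm{\kappa}_1\leq C$. Since $0<\alpha<\gamma-\frac12$, we also get
$$
\int_\sigma^\infty|\kappa(s)|\,ds\leq C\sigma^{-\alpha}\sum_{l\in\mathbb Z}(2^l\sigma)^\alpha(1+2^l\sigma)^{\frac12-\gamma}\leq C\sigma^{-\alpha}.
$$
This proves the claim.

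We apply Lemma \ref{displacement} to both vectors in (\ref{two vectors}). Part 2 of Lemma \ref{polynomial} allows us to move the base point from $u$ to $P_tw$, so
$$
D\big(P_tw,(tB)^jP_tT(b)w\big)\leq Ct\,\Phi'(u)Bu=-2Ct\,\frac{d}{dt}\Phi(P_{t/2}w).
$$
It remains to integrate against $dt/t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{semigroup}]
Suppose first that $X$ has a polynomial norm. Since $\eta$ is real and even, passing to the real or imaginary part of $b$ does not increase $\norm{\widehat b}_{\mathcal H^\gamma}$. So we may assume that $b$ is real and that $\norm{\widehat b}_{\mathcal H^\gamma}\leq1$.

Let $x\in X$ and $y=T(b)x$. The spectral radius of $b$ in the convolution algebra $L^1(\R)$ is $\norm{\widehat b}_\infty\leq c_\gamma$. Hence, for $\lambda\geq2c_\gamma$, the series
$$
b_\lambda=\sum_{n\geq1}(-1)^{n-1}\lambda^{-n}b^{*n}
$$
converges in $L^1(\R_+)$ to a real function. By (\ref{algebra}), $\norm{\widehat{b_\lambda}}_{\mathcal H^\gamma}\leq2/\lambda$. Moreover $b_\lambda*b+\lambda b_\lambda=b$, so that $T(b_\lambda)(y+\lambda x)=y$. Proposition \ref{upper} therefore gives
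$$
G(y+\lambda x,y)\leq C\lambda^{-2}\norm{y+\lambda x}^p.
$$

Let $K\geq2c_\gamma$. We apply Proposition \ref{lower} to $y$, and then part 3 of Lemma \ref{polynomial} for each $t$, with base point $P_ty$ and direction $P_tx$. By Tonelli's theorem,
$$
\norm{y}^p\leq C\,G(y,y)\leq\frac CK\int_K^{2K}G(y+\lambda x,y)\,d\lambda\leq\frac{C_0}{K^2}\big(\norm{y}^p+K^p\norm{x}^p\big),
$$
where $C_0$ depends only on $p$ and $\gamma$. We choose $K$ with $K^2\geq2C_0$. Then $\norm{y}\leq K\norm{x}$, which is (\ref{continuous}).

Now let $X=L^p(M)$ with $p^*$ even. By reflexivity, the adjoints $T_s^*$ form a $C_0$-semigroup of contractions on $L^{p^*}(M)$. So (\ref{continuous}) follows by duality.

Finally, let $\theta>\frac\pi2$ and $f\in H_0^\infty(\Sigma_\theta)$. Then $f(A)=T(b)$ with $\widehat b(\xi)=f(i\xi)$. Cauchy's estimates give $\norm{\widehat b}_{\mathcal H^1}\leq C_\theta\norm{f}_{H^\infty(\Sigma_\theta)}$. This proves the last assertion.
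\end{proof}

\section{The case of a single contraction}

\begin{proof}[Proof of Theorem \ref{main}]
By duality, it suffices to prove (\ref{discrete}) for a contraction $T$ on a space $X$ with a polynomial norm of degree $p$. The space $Y=L^p([0,1);X)$ also has such a norm. Extend each $F\in Y$ to $\R_+$ by $F(r+n)=T^nF(r)$, and put $(V_sF)(r)=F(r+s)$. Then $(V_s)_{s\geq0}$ is a $C_0$-semigroup of contractions on $Y$, and $V_1=\mathrm{Id}\otimes T$.

Let $P=\sum a_nz^n$ and $b=\big(\sum a_n\delta_n\big)*1_{[0,1]}*1_{[0,1]}$. We have
$$
\widehat b(\xi)=P(e^{-i\xi})\chi(\xi)^2,\qquad\chi(\xi)=\int_0^1e^{-is\xi}ds.
$$
Here $|\chi|\leq1$, $|\chi'|\leq1$ and $|\xi\chi(\xi)|=|1-e^{-i\xi}|$. Hence $\norm{\widehat b}_{\mathcal H^1}\leq C\norm{P}_{\rm Mik}$. Theorem \ref{semigroup} gives $\norm{\int b(s)V_s\,ds}\leq C\norm{P}_{\rm Mik}$.

Apply this operator to the constant function $x$, and integrate over $[0,1)$. The result is $P(T)q(T)x$, where
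$$
q(z)=\int_{[0,1]^3}z^{\lfloor r+s+s'\rfloor}\,dr\,ds\,ds'=\frac{1+4z+z^2}6.
$$
Thus $\norm{P(T)q(T)}\leq C\norm{P}_{\rm Mik}$.

It remains to treat $P(1-q)=\frac16(5+z)R$, where $R=(1-z)P$. We have $|R(0)|\leq\norm{P}_{\rm Mik}$, and $|R'|\leq\norm{P}_{\rm Mik}$ on the unit circle $\T$. By the Cauchy--Schwarz inequality, the coefficients of $R$ have $\ell^1$-norm at most $C\norm{P}_{\rm Mik}$. So $\norm{R(T)}\leq C\norm{P}_{\rm Mik}$, and the proof is complete.
\end{proof}

Interpolation between the exponents $(2k)^*$ and $2k$ gives a statement for all $p$.

\begin{cor}
Let $M$ be semifinite and $1<p<\infty$. Then (\ref{discrete}) and (\ref{continuous}) hold on $L^p(M)$ for every operator, respectively every $C_0$-semigroup, which acts contractively and consistently on all the spaces $L^q(M)$, $1<q<\infty$.
\end{cor}

\section{Invariant subspaces}

We will replace von Neumann's inequality by a Banach space version of the defect operator $(I-T^*T)^{1/2}$.

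\begin{defi}
Let $T$ be a contraction on a Banach space $X$. A \emph{defect operator} for $T$ is a linear map $\Delta$ from $X$ to some Banach space such that $\norm{\Delta}\leq2$ and, for some constant $K$ and all $x\in X$,
$$
\norm{x}\leq\norm{\Delta x}+\norm{Tx},\qquad\norm{\Delta x}^2\leq K\big(\norm{x}^2-\norm{Tx}^2\big).
$$
\end{defi}

In the next two statements, $1<p\leq2$ and $\tau$ is a semifinite normal faithful trace on $M$. We call a contraction $T$ on $L^p(M)$ \emph{interpolated} if there are bilinear forms $\Lambda_z$ on $L^1(M)\cap M$, for $0\leq\re z\leq1$, with the following properties. Each function $z\mapsto\Lambda_z(x,h)$ is bounded and continuous on the strip and holomorphic inside it. Moreover $\Lambda_{1/p}(x,h)=\tau(T(x)h)$ and
$$
|\Lambda_{is}(x,h)|\leq\norm{x}_\infty\norm{h}_1,\qquad|\Lambda_{1+is}(x,h)|\leq\norm{x}_1\norm{h}_\infty,\qquad s\in\R.
$$
The following lemma recovers $x$ from $Tx$ when little norm is lost. Complex interpolation is used for a similar purpose in the theory of recovery maps \cite{JRSWW}.

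\begin{lemma}\label{Harnack}
If $T$ is interpolated, there is a contraction $R$ on $L^p(M)$ such that
\begin{equation}\label{recovery}
\norm{x-RTx}_p^2\leq C_p\big(\norm{x}_p^2-\norm{Tx}_p^2\big),\qquad x\in L^p(M).
\end{equation}
\end{lemma}

\begin{proof}
By the three lines lemma, $\Lambda_{1/p^*}$ extends to a contractive form on $L^{p^*}(M)\times L^p(M)$. Hence the formula $\tau\big((Ry)^*g\big)=\Lambda_{1/p^*}(g,y^*)$ defines a linear contraction $R$ on $L^p(M)$.

Let $x=u|x|$ and $y=v|y|$ be unit vectors of $L^p(M)$, written in polar form. Suppose first that $|x|$ and $|y|$ have finite spectrum, and put
$$
F(z)=\Lambda_z\big(u|x|^{pz},|y|^{p(1-z)}v^*\big).
$$
We have $|F|\leq1$ on the boundary of the strip, hence on the whole strip. So $1-\re F$ is harmonic and nonnegative. Harnack's inequality at the points $1/p^*$ and $1/p$ gives
$$
1-\re\tau\big((Ry)^*u|x|^{p-1}\big)\leq C\Big(1-\re\tau\big(T(x)|y|^{p-1}v^*\big)\Big).
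$$
The duality map $x\mapsto u|x|^{p-1}$ is continuous, so this extends to all unit vectors $x$ and $y$.

Let $\rho=\norm{Tx}_p$. We may suppose that $\rho>0$, and we take $y=Tx/\rho$. Then the right-hand side equals $C(1-\rho)$. Testing against $u|x|^{p-1}$, we get $\norm{x+Ry}_p\geq2-C(1-\rho)$. By (\ref{convexity}), $\norm{x-Ry}_p^2\leq C(1-\rho)$. Since $\norm{Ry-RTx}_p\leq1-\rho$, we obtain (\ref{recovery}).
\end{proof}

Positive contractions can be approximated by interpolated ones. This is a noncommutative Schur test, of the kind proved by Coine, Laforge and Ricard \cite{CLR}. We include a proof, which uses Lindenstrauss's perturbation argument \cite{Lin}.

\begin{prop}\label{positive}
The conclusion of Lemma \ref{Harnack} holds for every positive contraction $T$ on $L^p(M)$.
\end{prop}

\begin{proof}
Suppose that $T_i\to T$ strongly and that each pair $(T_i,R_i)$ satisfies (\ref{recovery}). Then so does $(T,R)$, for any weak operator cluster point $R$ of $(R_i)$. The same argument applies to the compressions of $T$ to $L^p(eMe)$, where $e$ runs over a net of projections of finite trace increasing to $1$. So we may assume that $\tau(1)<\infty$, and it suffices to approximate $T$ in norm by interpolated contractions.

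For a positive map $W$, let $\lambda(W)$ be the supremum of $\tau(W(x)h)$ over positive unit vectors $x\in L^p(M)$ and $h\in L^{p^*}(M)$. Let $0<\varepsilon<\frac12$ and $\varepsilon_n=2^{-n}\varepsilon$. Put $W_1(x)=(1-2\varepsilon)T(x)+\varepsilon\tau(x)\tau(1)^{-1}1$. Given $W_n$, choose positive unit vectors $x_n$, $h_n$ with $\tau(W_n(x_n)h_n)\geq\lambda(W_n)-\varepsilon_n^2$, and put
$$
W_{n+1}(x)=W_n(x)+\varepsilon_n\,\tau\big(xx_n^{p-1}\big)\,h_n^{p^*-1}.
$$
Then $\lambda(W_{n+1})\geq\lambda(W_n)+\varepsilon_n-\varepsilon_n^2$. This forces
$$
\tau\big(x_{n+1}x_n^{p-1}\big)\,\tau\big(h_{n+1}h_n^{p^*-1}\big)\geq1-2\varepsilon_n.
$$
Both factors lie in $[0,1]$. By uniform convexity of power type, $(x_n)$ and $(h_n)$ converge. Denote their limits by $a$ and $d^{p-1}$, where $a,d$ are positive unit vectors of $L^p(M)$.

The limit $W$ of $(W_n)$ is a positive contraction, $\norm{W-T}\leq4\varepsilon$, and $\lambda=\lambda(W)\in(0,1]$ is attained at $(a,d^{p-1})$. The case of equality in H\"older's inequality gives
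$$
W(a)=\lambda d,\qquad W^*(d^{p-1})=\lambda a^{p-1}.
$$
Because of the second term of $W_1$, both $a$ and $d$ have bounded inverses. For $x,h\in M$, put
$$
\Lambda_z(x,h)=\tau\big(W(a^\omega xa^\omega)\,d^{-\omega}hd^{-\omega}\big),\qquad\omega=\frac{1-pz}2.
$$
On the strip, $a^\omega$ and $d^{-\omega}$ are bounded continuous functions with values in $L^{2p}(M)$ and $L^{2p^*}(M)$ respectively, and they are holomorphic inside it. The maps
$$
x\mapsto d^{-\frac12}W\big(a^{\frac12}xa^{\frac12}\big)d^{-\frac12},\qquad
h\mapsto a^{\frac{1-p}2}W^*\big(d^{\frac{p-1}2}hd^{\frac{p-1}2}\big)a^{\frac{1-p}2}
$$
are positive and send $1$ to $\lambda1$. They are therefore contractions on $M$. Since imaginary powers of $a$ and $d$ are unitary, this gives the two boundary estimates for $\Lambda_z$. Hence $W$ is interpolated.
\end{proof}

We now turn to Scott Brown's method \cite{Bro}. As in \cite{Esc} and \cite{AmM}, we combine it with Zenger's lemma \cite{BoD}, which is the following statement. Let $v_1,\ldots,v_k$ be linearly independent vectors of a complex normed space, and let $\beta_1,\ldots,\beta_k\geq0$ have sum $1$. Then there are $w\in\C^k$ and a functional $g$ such that $\norm{\sum w_iv_i}\leq1$, $\norm{g}\leq1$ and $w_i\langle v_i,g\rangle=\beta_i$ for all $i$.

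\begin{thm}\label{Brown}
Let $T$ be a contraction on a reflexive complex Banach space $X$. Suppose that each power $T^m$, $m\geq1$, has a defect operator $\Delta_m$, and that $\sigma(T)\cap\D$ is dominating. Then $T$ has a nontrivial closed invariant subspace.
\end{thm}

\begin{proof}
Assume that it has none. For $x\in X$ and $y\in X^*$, write $[x,y]=(\langle T^nx,y\rangle)_{n\geq0}$. For $\lambda\in\D$, write $e_\lambda=(\lambda^n)_{n\geq0}$. Let $\mathcal A$ be the linear space of those $y\in X^*$ for which
$$
K_y=\sup_{\norm{x}\leq1}\norm{[x,y]}_{\ell^2}<\infty.
$$
If $K_m$ is the constant attached to $\Delta_m$, a telescoping sum gives
\begin{equation}\label{telescope}
\sum_{n\geq0}\norm{\Delta_mT^nx}^2\leq mK_m\norm{x}^2.
\end{equation}
So $\mathcal A$ contains the range of $\Delta_m^*$. The identity $T^nu=\lambda^nu+\sum_{j<n}\lambda^{n-1-j}T^j(Tu-\lambda u)$ shows that
\begin{equation}\label{eigen}
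\norm{[u,y]-\langle u,y\rangle e_\lambda}_{\ell^2}\leq\frac{K_y}{1-|\lambda|}\norm{Tu-\lambda u},\qquad u\in X,\ y\in\mathcal A.
\end{equation}

\emph{Claim.} Let $\xi\in X$, $\zeta\in\mathcal A$, $|\theta|=1$ and $\varepsilon>0$. Let $\lambda_1,\ldots,\lambda_k\in\sigma(T)\cap\D$ be distinct, and let $\beta_1,\ldots,\beta_k>0$ have sum $\beta$. Then there are $x\in X$ and $y\in\mathcal A$, both of norm at most $5\sqrt\beta$, such that
$$
\Bnorm{[\xi+x,\zeta+y]-[\xi,\zeta]-\theta\sum_i\beta_ie_{\lambda_i}}_{\ell^2}<\varepsilon.
$$

Each $T-\lambda_i$ is injective and has dense range. So there are unit vectors $u_{i,n}$ with $(T-\lambda_i)u_{i,n}\to0$, and by reflexivity they tend weakly to $0$. For $w\in\C^k$, put $u_n(w)=\sum_iw_iu_{i,n}$. Applying to $u_n(w)$ the Lagrange polynomials of the points $\lambda_i$, evaluated at $T$, we find $L$ such that $\max_i|w_i|\leq L\norm{u_n(w)}$ for all $w$ and all large $n$. Choose $m$ with $L\sum_i|\lambda_i|^m\leq\frac14$. For large $n$ and all $w$, we then have $\norm{T^mu_n(w)}\leq\frac12\norm{u_n(w)}$, and so
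$$
\norm{\Delta_mu_n(w)}\geq\tfrac12\norm{u_n(w)}.
$$

By (\ref{telescope}), there is $N$ with $\beta\sum_{j>N}\norm{\Delta_mT^j\xi}^2<\varepsilon^2/4$. Let $F$ be the span of the vectors $\Delta_mT^j\xi$, $j\leq N$. For large $n$ and all $w$,
$$
\dist\big(\Delta_mu_n(w),F\big)\geq\tfrac15\norm{u_n(w)}.
$$
Indeed, otherwise we would find a weakly null subsequence of unit vectors $v_n=u_n(w_n)$ and $f\in F$ with $\limsup\norm{\Delta_mv_n-f}\leq\frac15$. Then $\norm{f}\leq\frac15$, so $\limsup\norm{\Delta_mv_n}\leq\frac25$, which is impossible.

We apply Zenger's lemma in the quotient by $F$. It gives $w$ and a functional $g$ vanishing on $F$ such that $\norm{u_n(w)}\leq5$, $\norm{g}\leq1$ and $w_i\langle\Delta_mu_{i,n},g\rangle=\beta_i/\beta$. Put
$$
x=\theta\sqrt\beta\,u_n(w),\qquad y=\sqrt\beta\,\Delta_m^*g.
$$
By the choice of $N$, we have $\norm{[\xi,y]}_{\ell^2}<\varepsilon/2$. The numbers $|w_i|$ and $K_y$ are bounded independently of $n$. Hence (\ref{eigen}) gives $[x,y]\to\theta\sum_i\beta_ie_{\lambda_i}$ and $[x,\zeta]\to0$ in $\ell^2$ as $n\to\infty$. This proves the claim.

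Let $\mathcal Q$ be the space of sequences $(\int_\T z^nf)_{n\geq0}$ with $f\in L^1(\T)$, equipped with the quotient norm. We have contractive inclusions $\ell^2\subset\mathcal Q\subset\ell^\infty$. The dual of $\mathcal Q$ is $H^\infty(\D)$, and $e_\lambda$ is the evaluation at $\lambda$. By the Hahn--Banach theorem, the unit ball of $\mathcal Q$ is the closed absolutely convex hull of $\{e_\lambda:\lambda\in\sigma(T)\cap\D\}$.

Start from $\xi_0=0$ and $\zeta_0=0$. Suppose that $\zeta_j\in\mathcal A$ and $\norm{e_0-[\xi_j,\zeta_j]}_{\mathcal Q}\leq4^{-j}$. Approximate this difference within $4^{-j-2}$ by a finite sum $\sum c_ie_{\lambda_i}$ with $\sum|c_i|\leq4^{-j}$. Split the real and imaginary parts of the $c_i$ according to their signs, and apply the claim four times. We obtain $\xi_{j+1}\in X$ and $\zeta_{j+1}\in\mathcal A$ such that
$$
\norm{e_0-[\xi_{j+1},\zeta_{j+1}]}_{\mathcal Q}\leq4^{-j-1},\qquad
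\norm{\xi_{j+1}-\xi_j},\ \norm{\zeta_{j+1}-\zeta_j}\leq20\cdot2^{-j}.
$$
The limits $\xi$ and $\zeta$ satisfy $\langle\xi,\zeta\rangle=1$ and $\langle T^n\xi,\zeta\rangle=0$ for all $n\geq1$. Since $T$ is injective, $T\xi$ is a nonzero vector which is not cyclic. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{invariant}]
The three classes are stable under powers and adjoints. By reflexivity we may assume that $p\leq2$. By Theorem \ref{Brown}, it suffices to find a defect operator for each $T$ in one of these classes.

In case 2, $T$ is interpolated, with $\Lambda_z$ independent of $z$. So in cases 1 and 2, Proposition \ref{positive} and Lemma \ref{Harnack} show that $\Delta=I-RT$ is a defect operator.

In case 3 we have $QJ=I$, so $J$ is an isometry. Put $\Delta=UJ-JT$. Clearly $\norm{\Delta}\leq2$ and $\norm{x}\leq\norm{\Delta x}+\norm{Tx}$. The contraction $Q$ sends the midpoint of $UJx$ and $JTx$ to $Tx$. Hence (\ref{convexity}) gives
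$$
\frac{p-1}4\norm{\Delta x}^2\leq\frac12\big(\norm{x}^2-\norm{Tx}^2\big).\qedhere
$$
\end{proof}

\section{Final remarks}

We have not answered Question \ref{question} for arbitrary contractions on $L^p(M)$ when neither $p$ nor $p^*$ is an even integer. Apart from the smoothness of $\Phi$, the polynomial hypothesis enters \S3 only through Lemma \ref{polynomial}. For the other exponents we have no noncommutative substitute for the extrapolation in part 3 of that lemma.

On Hilbert space, the hypothesis that $\sigma(T)\cap\D$ is dominating can be weakened to $\T\subset\sigma(T)$ \cite{BCP2}. We have not proved Theorem \ref{invariant} under this weaker hypothesis, nor for arbitrary contractions.

\end{document}
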